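\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}

\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\Gal{\operatorname{Gal}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[A Runge theorem for integral points]{A Runge theorem for integral points on $\A^1$-connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

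\begin{abstract}
We prove a Runge approximation theorem for integral points on $\A^1$-connected varieties over the function field of a real or complex curve. There is no restriction on the boundary or on the bad fibers. We deduce that over a real curve the only obstruction to strong approximation off one or two suitable places is topological. We also obtain Weierstrass approximation theorems for polynomial paths and trigonometric loops in real varieties.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A smooth variety is $\A^1$-connected if two general points of it can be joined by the image of an affine line. Chen and Zhu \cite{CZ-A1} developed the theory of these varieties as an open counterpart of rational connectedness, and took up their arithmetic in \cite{CZ}. For pairs whose boundary is a smooth rationally connected divisor, they constructed very free $\A^1$-curves over large fields, and proved Zariski density of integral points over complex function fields.

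We show that a statement of the first kind implies a much stronger statement of the second kind, whatever the boundary is. One very free $\A^1$-curve over the completion at a place suffices to approximate holomorphic sections by integral points with no pole elsewhere. The proof is compatible with complex conjugation. We state the results first over function fields, and then for varieties over $\RR$ and $\CC$.

\subsection{Over function fields}
Let $K$ be $\RR$ or $\CC$, let $B$ be a smooth projective geometrically connected $K$-curve, and put $F=K(B)$. The following was asked for $K=\CC$ in \cite[Question 1.3]{CZ}.

\begin{question}\label{q:strong}
Do $\A^1$-connected $F$-varieties satisfy strong approximation?
\end{question}

For $K=\CC$, positive answers were given for affine complete intersections of low degree \cite{CZ-strong} and for homogeneous spaces of semisimple groups \cite{CT}. Zariski density goes back to Hassett and Tschinkel \cite{HT-log}.

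In the proper case the question is the weak approximation conjecture of \cite{HT}. Benoist and Wittenberg \cite{BW} proposed a stronger property, tight approximation, which includes a Runge theorem and accounts for the topology of real points. It was recently established for rationally connected varieties by Wu \cite{Wu}, building on work of Du--Guo--Xie \cite{DGX} and Gournay \cite{Gournay}. These proofs insert rational curves over many small discs of the base. On an affine variety every such insertion creates a pole, so they do not produce integral points. Complex $\A^1$-connected varieties are also known to be Oka \cite{ADGWX}, but the approximating maps given by that theorem are only holomorphic.

Let $U$ be a smooth quasi-projective $F$-variety. By analogy with semisimple groups, call a place $v$ of $F$ \emph{isotropic} for $U$ if $U$ has a very free $\A^1$-curve defined over $F_v$. Such a curve can be chosen over the henselization $F_v^h$, whose elements are germs of meromorphic functions. The remaining terminology is fixed in Section \ref{ss:notations}. In particular, when $K=\RR$, all sections are required to commute with complex conjugation, and all subsets and divisors of $B(\CC)$ to be stable under it.

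\begin{thm}\label{thm:runge}
Let $S$ be a non-empty finite set of places, and let $\cU\to B\setminus S$ be a model of $U$. For each $v\in S$, let $c_v$ be a very free $\A^1$-curve on $U$ defined over $F^h_v$. Let $\Omega\subset (B\setminus S)(\CC)$ be a compact set such that every component of $B(\CC)\setminus\Omega$ meets $S(\CC)$, and let $\Lambda$ be an effective divisor supported in $\Omega$.

Let $\sigma$ be a continuous section of $\cU(\CC)\to (B\setminus S)(\CC)$ which is holomorphic near $\Omega$, and equal to the germ $c_v(0)$ near each $v\in S$. Then $\sigma|_\Omega$ is a uniform limit of algebraic sections $B\setminus S\to\cU$, defined over $K$, which agree with $\sigma$ on $\Lambda$.
\end{thm}

Thus, once the curves $c_v$ are given, approximation by integral points is reduced to a problem of extending continuous sections. For projective $U$ the result is covered by \cite{DGX,Wu}. The main arithmetic consequence is the following.

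\begin{thm}\label{thm:strong}
Let $U$ be $\A^1$-connected, and let $v$ be a complex isotropic place. Put $S=\{v\}$ if $U$ is simply connected. Otherwise put $S=\{v,v'\}$, where $v'$ is any other complex place. Let $\cU\to B\setminus S$ be a surjective model, and let $x_i\in\cU(\widehat{\cO}_{b_i})$ be local points at finitely many distinct places $b_i\notin S$. The following are equivalent:
\begin{enumerate}
\item $(x_i)$ lies in the closure of the set of integral points $\cU(B\setminus S)$;
\item $\cU(\RR)\to B(\RR)$ has a continuous section which takes the value $x_i(b_i)$ at every real $b_i$.
\end{enumerate}
Condition {\rm(2)} is empty if $K=\CC$. In particular, $U$ satisfies strong approximation off $S$ if $F$ has no real place, or if $U_b(\RR)$ is connected for all but finitely many $b\in B(\RR)$.
\end{thm}

All but finitely many complex places are isotropic for an $\A^1$-connected variety. Indeed, a very free $\A^1$-curve exists over some finite extension of $F$, and this extension embeds in $F_v\cong\CC((t))$ whenever it is unramified at $v$. For the pairs studied in \cite{CZ}, every complex place is isotropic, by \cite{GHS} and \cite[Theorem 1.1]{CZ}.

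We do not settle here whether the finitely many remaining complex places are isotropic in general. At real places the hypothesis cannot be dropped: all $\RR[t]$-points of the sphere $x^2+y^2+z^2=1$ are constant.

\subsection{Over the real and complex numbers}
For constant families, Theorem \ref{thm:runge} extends the classical theorems of Weierstrass and Runge to nonlinear targets.

\begin{thm}\label{thm:weierstrass}
Let $V$ be a smooth quasi-projective $K$-variety.
\begin{enumerate}
\item Let $K=\RR$, and let $M$ be a connected component of $V(\RR)$. Every continuous path $[0,1]\to M$ is a uniform limit of morphisms $\A^1_\RR\to V$ with the same values at $0$ and $1$ if and only if some real very free $\A^1$-curve meets $M$.
\item Let $K=\RR$, and let $V$ be $\A^1$-connected. Every loop in $V(\RR)$ which is contractible in $V(\CC)$ is a uniform limit of morphisms from the affine circle $x^2+y^2=1$ to $V$.
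\item Let $K=\CC$, and let $V$ be simply connected. Then $V$ has the algebraic Oka-1 property of \cite{FL} if and only if it is $\A^1$-connected.
\end{enumerate}
\end{thm}

For affine $V$, the loops in (2) are given by trigonometric polynomials. For projective $V$, part (3) is due to \cite{DGX}.

Theorem \ref{thm:strong} also gives a version of the Fej\'er--Riesz theorem for higher powers. Finiteness of the number of summands was proved by Kowalczyk \cite{Kowalczyk}.

\begin{corollary}\label{cor:powers}
Let $C$ be a smooth geometrically connected affine real curve with a non-real point at infinity, and let $k\geq2$ be even. Then every sum of $k$-th powers in $\RR[C]$ is a sum of $k+1$ such powers.
\end{corollary}

The proof of Theorem \ref{thm:runge} uses no combs. We surround each point of $S$ by a large disc with coordinate $\zeta$. Along a circle $|\zeta|=\rho$ we find a holomorphic family of $\A^1$-curves $w\mapsto c(z,w)$ starting at $\sigma(z)$, whose ends at infinity extend across the disc. Then $c(z,(\rho/\zeta)^d)$ is exponentially close to $\sigma$ just outside the circle. Just inside, it is exponentially close to a section with a single pole at the center.

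Substituting a high power of the variable into a family of discs is the Riemann--Hilbert method of Forstneri\v c and Globevnik \cite{FG}. The correction of the error follows the gluing of sprays in \cite{DF}. The point here is that a family of $\A^1$-curves with prescribed ends makes both sides of the circle match.

\subsection{Notations}\label{ss:notations}

The varieties $U$ and $V$ are geometrically integral of dimension $n\geq1$. Fix a smooth projective compactification $X$ of $U$ whose boundary $D$ is a strict normal crossings divisor. A \emph{very free $\A^1$-curve} over a field $k\supset F$ is a morphism $c:\PP^1_k\to X_k$ such that $c(\A^1_k)\subset U_k$ and $c^*T_X(-\log D)$ is ample. We allow $c(\infty)\in U$. In characteristic zero, $U$ is $\A^1$-connected if and only if such a curve exists over the algebraic closure \cite{CZ-A1}. We write $w$ for the coordinate on $\A^1$, and $\tau=1/w$.

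Put $G=\Gal(\CC/K)$, $\Sigma=B(\CC)$ and $\Sigma_S=(B\setminus S)(\CC)$. A \emph{place} is a closed point of $B$. It is \emph{real} or \emph{complex} according to its residue field. The field $F_v^h$ is the algebraic closure of $F$ in $F_v$. For a smooth $F$-scheme, the $F_v^h$-points are dense in the $F_v$-points. A construction at one point of $\Sigma$ is always accompanied by the conjugate construction at the conjugate point.

A \emph{model} of $U$ is a smooth quasi-projective morphism to an open subset of $B$ with generic fiber $U$. Given $F_b$-points of $U$ at finitely many places $b$ outside this open subset, the model can be extended over these places so that the points become integral. To see this, resolve a projective closure, blow up the closed points of the local sections until they leave the closure of the boundary, and discard that closure and the non-smooth locus. Thus smoothness of models is no restriction in approximation problems.

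Outside a finite subset of $\Sigma$, a model is a topological fiber bundle with connected fibers \cite{Verdier}. We call $U$ \emph{simply connected} if these fibers are. \emph{Strong approximation off $S$} means that $U(F)$ is dense in the space of adelic points away from $S$.

\section{Gluing along a circle}\label{sec:glue}

We first record two standard analytic facts in equivariant form.

\begin{lemma}\label{lem:analytic}
Let $O\subset\Sigma_S$ be open. Let $Y\to O$ be the pull-back of a smooth morphism of quasi-projective $K$-schemes along an equivariant holomorphic map.
\begin{enumerate}
\item For a holomorphic section $\sigma$, there is an equivariant biholomorphism over $O$ from a neighborhood of the zero section of $\sigma^*T_{Y/O}$ onto a neighborhood of $\sigma(O)$, taking the zero section to $\sigma$.
\item Let $L\subset O$ be the union of a smoothly bounded compact set $\Omega$ and finitely many points, smooth arcs and circles, meeting only at ends of arcs. Let $\sigma$ be a continuous section over $L$ which is holomorphic near $\Omega$. Then $\sigma$ is a uniform limit on $L$ of sections which are holomorphic near $L$ and agree with $\sigma$ on a given divisor supported in $\Omega$. They can be chosen to meet a given nowhere dense closed analytic subset of $Y$ at isolated points only.
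\item If $\sigma$ in {\rm(2)} is defined on all of $O$, the approximating sections can be taken continuous on $O$, uniformly close to $\sigma$, and equal to $\sigma$ outside a given neighborhood of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jouanolou's device \cite{Jouanolou}, there is an affine bundle $\widetilde Y\to Y$ such that $\widetilde Y$ is a closed $G$-stable submanifold of $O\times\CC^m$. Since $\widetilde Y$ is Stein, $T_{\widetilde Y/O}$ has a holomorphic complement in the trivial bundle, which we make equivariant by averaging the projection. It defines an equivariant holomorphic retraction over $O$ from a neighborhood of $\widetilde Y$ onto $\widetilde Y$. Let $q$ be its composite with $\widetilde Y\to Y$. This is a submersion.

A section $\sigma$ of $Y$ lifts to an equivariant section $\widetilde\sigma$ of $\widetilde Y$. The lift can be taken holomorphic on $O$ in case (1), and near $\Omega$ in cases (2) and (3), since open Riemann surfaces are Stein.

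For (1), split $\widetilde\sigma^*T_{\widetilde Y/O}\to\sigma^*T_{Y/O}$ equivariantly and use $u\mapsto q(\widetilde\sigma+u)$.

For (2), approximate the $\CC^m$-valued function $\widetilde\sigma$ by the Mergelyan--Bishop theorem \cite{Bishop}, applied with $\Omega$ slightly enlarged. Correct finitely many jets, average over $G$, and compose with $q$. To obtain the last assertion of (2), add $ha$ before composing with $q$, where $h$ is a nonzero regular function on $B\setminus S$ vanishing on the divisor and $a\in K^m$ is small and general.

For (3), interpolate between $\widetilde\sigma$ and its approximation with an invariant cutoff function.
\end{proof}

Next we turn contact conditions along $D$ into ordinary incidence conditions. The variety $W$ below plays the role of the expansion in \cite[Section 2]{CZ}.

\begin{construction}\label{con:W}
Fix $v\in S$. Let $D_i$ be the components of $D$, and let $m_i\geq0$ be the contact order of $c_v$ with $D_i$ at $\infty$. Blow up $X\times\PP^1$ along $\prod_i(I_{D_i}+I_\infty^{m_i})$. Let $W$ be the open subset of the blow-up on which $I_{D_i}$ and $I_\infty^{m_i}$ generate the same ideal for every $i$. Then
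\[
W|_{\A^1}=U\times\A^1 .
\]
If $x_i$ are local equations of the $D_i$, then near its fiber $W_\infty$ the variety $W$ is obtained by adjoining units $u_i$ with $x_i=\tau^{m_i}u_i$. Hence $W\to\PP^1$ is smooth, and $T_{W/\PP^1}$ is the pull-back of $T_X(-\log D)$. The curve $c_v$ lifts to a section of $W\to\PP^1$ with ample normal bundle.

Let $H$ be a quasi-projective open subscheme of the $F$-scheme of sections with ample normal bundle, containing $c_v$. An ample bundle $N$ on $\PP^1$ has $H^1(N(-2))=0$. Therefore the evaluation morphism
\begin{equation}\label{equ:ev}
(e_0,e_\infty):H\longrightarrow U\times W_\infty
\end{equation}
is smooth \cite[II.3.5]{Kollar}.

Choose a finite extension $F'\subset F_v^h$ of $F$ over which $c_v$ is defined, and let $B'\to B$ be the corresponding cover. Put
\[
y=e_\infty(c_v)\in W_\infty(F'),\qquad H_y=e_\infty^{-1}(y).
\]
The morphism $e_0:H_y\to U_{F'}$ is smooth. Normalize $U_{F'}$ in the function fields of the components of $H_y$ and shrink. We find a reduced divisor $R\subset U$ such that, over the complement of $R$, the morphism $e_0$ factors as
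\begin{equation}\label{equ:stein}
H_y\setminus e_0^{-1}(R)\longrightarrow T\longrightarrow (U\setminus R)_{F'} .
\end{equation}
Here the first arrow is smooth and surjective with geometrically connected fibers, and the second is finite \'etale. We use the same $R$ for all $v\in S$, and also write $R$ for its closure in $\cU$. Let $\nu$ be a bound for the degrees of the covers $T$.

Choose \'etale coordinates $(\tau,\eta_1,\dots,\eta_n)$ on $W_{F'}$ vanishing at $y$. A small affine neighborhood of $y$ maps into an affine open subset of $X$, and has a presentation
\begin{equation}\label{equ:presentation}
\xi_j=g_j(\tau,\eta,\xi)\quad (1\leq j\leq l),\qquad g_j\in(\tau,\eta)+(\xi)^2\subset F'[\tau,\eta,\xi],
\end{equation}
in which $y$ is the origin.

Finally, fix a non-empty finite set $Z\subset\Sigma_S$ such that, away from $Z\cup S(\CC)$, all the covers $B'\to B$ are unramified and all the objects above spread out with their stated properties, compatibly with $\cU$.
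\end{construction}

Let $s\in\Sigma$ lie over $v$. Let $\Delta\subset\Sigma$ be a domain containing $s$ and no other point of $Z\cup S(\CC)$, and let $\zeta$ be a biholomorphism from $\Delta$ onto the unit disc with $\zeta(s)=0$. If $s$ is real, we require $\Delta$ to be $G$-stable and $\zeta$ to be equivariant. The inclusion $F'\subset F_v^h$ gives a germ of a section of $B'\to B$ at $s$, and this germ extends to $\Delta$. So $y$, $H_y$ and $T$ are defined over all of $\Delta\setminus\{s\}$, however large $\Delta$ is.

\begin{lemma}\label{lem:chart}
For each $r<1$ there are $a\in\mathbb N$, $\epsilon>0$ and an equivariant holomorphic map
\[
\Psi(z,\tau,\eta)\in W_z,\qquad 0<|\zeta(z)|\leq r,\quad |\tau|<\epsilon|\zeta(z)|^{2a},\quad |\eta|<\epsilon,
\]
with the following properties. It lies over the point $\tau$ of $\PP^1$, it is an open embedding for fixed $z$, and $\Psi(z,0,0)=y(z)$. Its coordinates in the presentation \eqref{equ:presentation} are holomorphic functions of $(\zeta,\tau\zeta^{-2a},\eta)$, also at $\zeta=0$.
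\end{lemma}

\begin{proof}
The coefficients of the $g_j$ are holomorphic on $\Delta\setminus\{s\}$. Let $a$ bound the orders of their poles at $s$. Substitute $(\zeta^{2a}\tau',\zeta^{2a}\eta',\zeta^a\xi')$ for $(\tau,\eta,\xi)$, and divide by $\zeta^a$. The equations keep the form \eqref{equ:presentation}, and now have holomorphic coefficients on $\Delta$. By the implicit function theorem and compactness, they can be solved for $\xi'$ when $|\zeta|\leq r$ and $|\tau'|,|\eta'|<\epsilon$. The solution is equivariant by uniqueness. Rename $\eta'$ as $\eta$.
\end{proof}

\begin{definition}\label{def:collar}
An \emph{$\A^1$-collar} consists of the following equivariant data:
\begin{enumerate}
\item disjoint discs $(\Delta_s,\zeta)$ as above, one for each $s\in S(\CC)$, and a radius $0<\rho<1$;
\item a holomorphic section $\sigma$ of $\cU$ near $\Sigma\setminus\bigcup_s\{|\zeta|<\rho\}$;
\item near each circle $\{|\zeta|=\rho\}$, a holomorphic section $c$ of $H_y$ with $e_0\circ c=\sigma$.
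\end{enumerate}
We call $L=\Sigma\setminus\bigcup_s\Delta_s$ the \emph{core} of the collar.
\end{definition}

\begin{proposition}\label{prop:glue}
Consider an $\A^1$-collar, and an effective divisor $\Lambda$ supported in its core $L$. There is $\theta<1$ such that for all large $d$ there is an algebraic section $f_d:B\setminus S\to\cU$, defined over $K$, which agrees with $\sigma$ on $\Lambda$ and is within distance $O(\theta^d)$ of $\sigma$ on $L$.
\end{proposition}

\begin{proof}
Choose radii $r_1<r_2<\rho<r_3<r_4$ such that $\sigma$ and $c$ are defined near the annuli $r_1\leq|\zeta|\leq r_4$. Cover $\Sigma$ by the three open sets
\[
I=\Sigma\setminus\bigcup_s\{|\zeta|\leq r_3\},\qquad A=\bigcup_s\{r_1<|\zeta|<r_4\},\qquad P=\bigcup_s\{|\zeta|<r_2\}.
\]
Put $w_d=(\rho/\zeta)^d$, $\tau_d=1/w_d$ and $\theta=\max(\rho/r_3,\,r_2/\rho)$. Then
\begin{equation}\label{equ:small}
|w_d|\leq\theta^d\ \text{ on }A\cap I,\qquad |\tau_d|\leq\theta^d\ \text{ on }P .
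\end{equation}
Nothing in the first two steps depends on $d$.

\bigskip
{\sc Step 1. Deform the collar.}

Let $E=\sigma^*T_{\cU/B}$, a vector bundle near the closure of $I\cup A$. Let $\Phi(z,u)$, for small $u\in E_z$, be the chart around $\sigma$ given by Lemma \ref{lem:analytic}(1). Let $\Psi$ be given by Lemma \ref{lem:chart} for some $r>r_4$.

Apply Lemma \ref{lem:analytic}(1) to $c$, regarded as a section of $H$. The differential of \eqref{equ:ev} along $c$ is surjective, so it has an equivariant holomorphic splitting over the annuli. The inverse function theorem now gives an equivariant holomorphic family of sections of $W_z\to\PP^1$,
\[
w\longmapsto C(z,w;u,\eta),\qquad z\in\overline A,\quad (u,\eta)\in E_z\oplus\CC^n\text{ small},
\]
whose value at $w=0$ is $\Phi(z,u)$ and whose value at $w=\infty$ is $\Psi(z,0,\eta)$.

For small $w$ and small $\tau$ respectively, define $\alpha\in E_z$ and $\beta\in\CC^n$ by
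\begin{equation}\label{equ:errors}
\begin{aligned}
C(z,w;u,\eta)&=\big(\Phi(z,u+\alpha(z,w,u,\eta)),\,w\big),\\
C(z,1/\tau;u,\eta)&=\Psi\big(z,\tau,\eta+\beta(z,\tau,u,\eta)\big).
\end{aligned}
\end{equation}
These are holomorphic functions, which vanish for $w=0$ and for $\tau=0$ respectively. By compactness there is $\delta>0$ such that, for $z\in\overline A$ and $|u|,|\eta|\leq\delta$,
\begin{equation}\label{equ:estimate}
|\alpha|+|\partial_{u,\eta}\alpha|=O(|w|),\qquad |\beta|+|\partial_{u,\eta}\beta|=O(|\tau|).
\end{equation}

\bigskip
{\sc Step 2. Solve the linear problem.}

We use the supremum norm on spaces of bounded equivariant holomorphic sections. We claim that every such section $g$ of $E$ on $A\cap I$ can be written as
\[
g=g_I-g_A ,
\]
where $g_I$ is a section on $I$ vanishing on $\Lambda$, $g_A$ is a section on $A$, and $g\mapsto(g_I,g_A)$ is a bounded $K$-linear operator.

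First ignore $G$. The bundle $E$ is trivial on the annuli, so it extends to a bundle on $\Sigma$. Twist it by $-\Lambda$ and by a large multiple of $S$, to get a bundle $E'$ with $H^1(\Sigma,E')=0$. Put $A'=\bigcup_s\{|\zeta|<r_4\}$. Then $g=g_I-g_{A'}$ for holomorphic sections of $E'$ on $I$ and on $A'$. Each of the two is bounded on its own side of the circles $|\zeta|=(r_3+r_4)/2$, and then on the other side because $g$ is bounded.

So the difference map between the spaces of bounded sections is surjective. Its kernel $H^0(\Sigma,E')$ has finite dimension, hence it has a bounded right inverse. Restrict from $A'$ to $A$ and average over $G$. This proves the claim.

Similarly, Laurent expansion writes every bounded holomorphic function $h:A\cap P\to\CC^n$ as $h=h_P-h_A$, with $h_P$ holomorphic on $P$ and $h_A$ holomorphic on $A$. This operator is bounded and equivariant.

\bigskip
{\sc Step 3. Solve the nonlinear problem.}

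Let $(u,\eta)$ be an equivariant holomorphic section of $E\oplus\CC^n$ on $A$ of norm at most $\delta$. For large $d$, put
\[
g=\alpha(z,w_d,u,\eta)\ \text{ on }A\cap I,\qquad h=\beta(z,\tau_d,u,\eta)\ \text{ on }A\cap P .
\]
By \eqref{equ:small}, \eqref{equ:estimate} and Step 2, the map $(u,\eta)\mapsto(g_A,h_A)$ has values of norm $O(\theta^d)$ and Lipschitz constant $O(\theta^d)$. For large $d$ it is a contraction of the closed $\delta$-ball. At its fixed point we have
\begin{equation}\label{equ:match}
u+g=g_I\ \text{ on }A\cap I,\qquad \eta+h=h_P\ \text{ on }A\cap P,
\end{equation}
and $g_I$ and $h_P$ have norm $O(\theta^d)$.

\bigskip
{\sc Step 4. Assemble the section.}

Let $p:W|_{\A^1}\to U$ be the projection. Define
\[
f_d(z)=\begin{cases}
\Phi(z,g_I(z)) & z\in I,\\
p\,C(z,w_d(z);u(z),\eta(z)) & z\in A,\\
p\,\Psi(z,\tau_d(z),h_P(z)) & z\in P\setminus S(\CC).
\end{cases}
\]
For $d\geq2a$ we have $|\tau_d\zeta^{-2a}|\leq\theta^dr_2^{-2a}$ on $P$, so $\Psi$ is defined in the last line when $d$ is large. The projection $p$ is defined in the last two lines because $\tau_d$ vanishes only at $S(\CC)$. The three formulas agree on overlaps by \eqref{equ:errors} and \eqref{equ:match}.

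Thus $f_d$ is an equivariant holomorphic section of $\cU$ over $\Sigma_S$. It agrees with $\sigma$ on $\Lambda$, and is within $O(\theta^d)$ of $\sigma$ on $I\supset L$. By the last assertion of Lemma \ref{lem:chart}, its coordinates on $X$ are meromorphic at $S(\CC)$. So it is algebraic, and by equivariance it is defined over $K$.
\end{proof}

\section{Runge approximation}\label{sec:runge}

\begin{proof}[Proof of Theorem \ref{thm:runge}]
We modify $\sigma$ finitely many times, until it is part of an $\A^1$-collar whose core contains $\Omega$. Each modification is arbitrarily small on $\Omega$ and preserves $\sigma|_\Lambda$. Proposition \ref{prop:glue} then finishes the proof.

Call a compact subset of $\Sigma_S$ \emph{Runge} if every component of its complement in $\Sigma$ meets $S(\CC)$. Such a set has arbitrarily small smoothly bounded Runge neighborhoods. So we may assume that $\Omega$ is smoothly bounded.

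\bigskip
{\sc Step 1. General position near $S$.}

Let $s$ lie over $v\in S$. Apply the proof of Lemma \ref{lem:chart} to the smooth $F'$-scheme $H_y$ at the point $c_v$. We get a family $c_v^\lambda(z)$ of sections of $H_y$ over a punctured neighborhood of $s$, meromorphic at $s$, with $c_v^0=c_v$. For fixed $z$, the map $\lambda\mapsto c_v^\lambda(z)$ is a local chart.

Choose a small general $\lambda$, real if $s$ is real. Since $e_0$ is smooth, $e_0\circ c_v^\lambda$ is not contained in $R$. Being meromorphic, it avoids $R$ on a punctured neighborhood of $s$. Replace $\sigma(z)$ by $e_0(c_v^{\chi(z)\lambda}(z))$, where $\chi$ is an invariant cutoff function with small support and equal to $1$ near $s$.

We obtain disjoint closed discs $Q_s$ around the points $s\in S(\CC)$, permuted by $G$ and disjoint from $\Omega\cup Z$, such that:
\begin{itemize}
\item[$(*)$] over $Q_s\setminus\{s\}$, the section $\sigma$ avoids $R$ and lifts to an equivariant continuous section of $H_y$.
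\end{itemize}
Since $e_0$ is an equivariant submersion, $(*)$ survives sufficiently small perturbations of $\sigma$ supported in a fixed compact subset of $\Sigma_S$. It will therefore hold throughout.

\bigskip
{\sc Step 2. Cover the bad points and the real locus.}

Let $\Omega_0$ be the union of $\Omega$, $Z$, and, if $K=\RR$, the closure of $B(\RR)\setminus\bigcup_sQ_s$. This set is Runge. Indeed, a point outside $\Omega_0$ can be joined to $S(\CC)$ by a path avoiding $\Omega\cup Z$. Reflect the remainder of the path each time it crosses the real locus, and then push it off the real locus. The new path avoids $\Omega_0$, and still ends in $S(\CC)$.

By Lemma \ref{lem:analytic} we may assume that $\sigma$ is holomorphic near $\Omega_0$, and meets $R$ there at isolated points only. Let $\Omega_1$ be a small smoothly bounded regular neighborhood of $\Omega_0$ such that $\sigma(\partial\Omega_1)$ avoids $R$. It is Runge. The real points outside $\Omega_1$ form disjoint open arcs $J_s\subset Q_s$, one around each real point $s$ of $S$.

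\bigskip
{\sc Step 3. Correct the intersections with $R$.}

The group $G$ acts freely on $\Sigma\setminus(\Omega_1\cup\bigcup_sQ_s)$, and $\sigma$ avoids $R$ along the boundary of this open set. The locus where $R$ is not smooth over $B$ has complex codimension at least two in $\cU$. After a small perturbation supported in this open set, $\sigma$ avoids that locus there and meets $R$ transversally at finitely many points.

Near such a point choose holomorphic coordinates $(z,x_1,\dots,x_n)$ on a polydisc in $\cU(\CC)$, with $R=\{x_1=0\}$. On a small circle around the point, $x_1\circ\sigma$ has winding number $\pm1$. Inside the circle we can replace $\sigma$ by a continuous section of the polydisc, with the same boundary values, such that $x_1\circ\sigma$ has any prescribed finite set of zeros and any prescribed germs at them. The only condition is that the local degrees add up to the winding number. We make the following choices.
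\begin{itemize}
\item For winding number $+1$, take one simple zero, near which $\sigma$ is holomorphic.
\item For winding number $-1$, take $\nu!-1$ such zeros, and one further zero of local degree $-\nu!$.
\end{itemize}
Let $N$ be the set of zeros of degree $-\nu!$. Let $\Omega_2$ be the union of $\Omega_1$ with small closed discs around all the other zeros. Then $\Omega_2$ is Runge and $\sigma$ is holomorphic near it. Outside the interior of $\Omega_2$, the section $\sigma$ meets $R$ exactly over $N$.

\bigskip
{\sc Step 4. Cut the complement into discs.}

Consider the closure of $(\Sigma\setminus\Omega_2)/G$. It is a compact surface whose boundary consists of $\partial\Omega_2/G$ and the arcs $J_s$. Mark these arcs, and the interior points given by the complex places in $S$. Every component carries a mark and has non-empty boundary, and every boundary circle meets $\partial\Omega_2/G$.

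Cut this surface into discs, each with exactly one mark, along disjoint arcs which end on $\partial\Omega_2/G$ and avoid the marks and the image of $N$. Let $L\subset\Sigma$ be the union of $\Omega_2$ and the preimages of the cuts. Then $\Sigma\setminus L$ is a disjoint union of simply connected domains $\Delta_s$, one for each $s\in S(\CC)$. If $s$ is real, then $\Delta_s$ is $G$-stable with real locus $J_s$. As $L$ has interior points, each $\Delta_s$ is conformally a disc. Choose equivariant uniformizing coordinates $\zeta$ centered at the points $s$.

By Lemma \ref{lem:analytic}, a small perturbation supported near $L$ makes $\sigma$ holomorphic near $L$. Since $\sigma$ avoids $R$ on the boundary of $L$, it still meets $R$ outside $L$ only over $N$, with the same local degrees. Choose $\rho<1$ so close to $1$ that $\sigma$ is holomorphic near $\Sigma\setminus\bigcup_s\{|\zeta|<\rho\}$ and that $|\zeta|<\rho$ on $N$.

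\bigskip
{\sc Step 5. Attach the $\A^1$-curves.}

Fix $s$. Since $Z\subset L$, the factorization \eqref{equ:stein} is defined over $\Delta_s\setminus\{s\}$. The pull-back $\sigma^*T$ is a covering of $\Delta_s\setminus(\{s\}\cup N)$ of degree at most $\nu$. Its monodromy around a point of $N$ is the $(-\nu!)$-th power of the monodromy of $T$ around $R$, so it is trivial. Hence $\sigma^*T$ extends to a covering of $\Delta_s\setminus\{s\}$.

By $(*)$ this covering has a section near $s$. A small loop around $s$ generates the fundamental group of $\Delta_s\setminus\{s\}$, so the section extends to a section $t$ over the whole punctured disc. If $s$ is real, then along $J_s\setminus\{s\}$ the section $t$ is the one induced by the lift in $(*)$.

Pull back the first arrow of \eqref{equ:stein} along the restriction of $t$ to the circle $\gamma=\{|\zeta|=\rho\}$. We get a surjective submersion onto $\gamma$ with connected fibers. Such a submersion has a continuous section with prescribed values at finitely many points: local sections can be joined along paths in the fibers, near which the submersion is a product.

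If $s$ is not real, take any continuous section. If $s$ is real, take a section over the upper half of $\gamma$ whose values at the two ends are the real points given by $(*)$, and extend it by conjugation. In both cases we have an equivariant continuous lift of $\sigma|_\gamma$ to $H_y$.

Finally apply Lemma \ref{lem:analytic}(2) to the pull-back of $e_0:H_y\to U_{F'}$ along $\sigma$, over an annulus around $\gamma$. It gives a holomorphic section $c$ of $H_y$ near $\gamma$ with $e_0\circ c=\sigma$. This completes an $\A^1$-collar with core $L\supset\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weierstrass}]
We apply Theorem \ref{thm:runge} to the constant model and to a constant curve $c_v=c$. The condition near $S$ is then that $\sigma$ is locally constant, with value $c(0)$ or its conjugate.

For (1), let $c$ be real with $c(0)\in M$, and take $B=\PP^1$ and $S=\{\infty\}$. We may assume that the given path is constant near $0$ and near $1$. Extend it to $\RR$ as follows: start at $c(0)$, go to the beginning of the path, follow the path, and then retrace the whole route. The resulting loop is contractible. So it extends over the upper half-plane, and the extension can be taken constant near $0$, $1$ and $\infty$. Extend by conjugation. By Lemma \ref{lem:analytic} we may make the map holomorphic near $\Omega=[0,1]$, keeping its values at $0$ and $1$. Now Theorem \ref{thm:runge} applies.

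For (2), let $B$ be the projective conic, $S$ its place at infinity, and $\Omega=B(\RR)$. The loop extends over one hemisphere, with value $c(0)$ near the pole. Extend by conjugation and conclude in the same way.

For (3), recall what the algebraic Oka-1 property asks. A continuous map from a smooth affine curve to $V$, holomorphic near a Runge compact set, should be approximable on that set by morphisms homotopic to it, with finitely many prescribed jets. Since $V$ is simply connected, the map can be made equal to $c(0)$ near the punctures, and any two maps from the curve to $V$ are homotopic. So $\A^1$-connectedness is sufficient by Theorem \ref{thm:runge}.

It remains to prove the converses in (1) and (3). Put $M=V(\CC)$ in case (3). Every pair of points of $M$ is then of the form $(f(0),f(1))$ for a morphism $f:\A^1_K\to V$. These morphisms lie in countably many families with smooth base and constant contact orders at $\infty$. By Sard's theorem, one of the maps $f\mapsto(f(0),f(1))$ is submersive at a $K$-point $f$ with $f(0)\in M$. First-order deformations in such a family are sections of the pull-back of the log tangent bundle. The sections of this bundle therefore take arbitrary values at $0$ and $1$, so it is ample.
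\end{proof}

\section{Strong approximation}\label{sec:strong}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
An integral point close enough to $(x_i)$ restricts to a section over $B(\RR)$ as in (2). Conversely, assume (2). We construct a continuous section to which Theorem \ref{thm:runge} applies.

\bigskip
{\sc Step 1. Local sections.}

Choose a finite set $Z'\subset\Sigma$, containing the points above $S$ and above the $b_i$, outside of which $\cU(\CC)$ is a fiber bundle with connected fibers. Choose a very free $\A^1$-curve $c_v$ over $F_v^h$, and put $\sigma=c_v(0)$ near $v$. Near $b_i$, let $\sigma$ be a holomorphic section which agrees with $x_i$ to the required order. It exists because the model is smooth.

A small modification of the section in (2) agrees with these germs at the real $b_i$. It then extends equivariantly to a neighborhood of $B(\RR)$, by the retraction in the proof of Lemma \ref{lem:analytic}. At the remaining points of $Z'\setminus S(\CC)$, choose arbitrary local sections, using that the model is surjective.

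The rest of $\Sigma_S$ has a free $G$-action, and its quotient is a connected surface. Equivariant sections over it are sections of a fiber bundle on this quotient. If $U$ is simply connected, there is no obstruction to extending $\sigma$. Otherwise the quotient has a puncture at $v'$. It then retracts onto a graph relative to its boundary, and $\sigma$ extends because the fibers are connected. In both cases $\sigma$ is now defined on $\Sigma_S$.

\bigskip
{\sc Step 2. Fill in the second place.}

This step is needed only if $U$ is not simply connected. A general fiber $U_b$ is $\A^1$-connected, so there is a dominant morphism $Y\times\A^1\to U_b$, with $Y$ smooth and connected, which contracts $Y\times\{0\}$. The induced map on fundamental groups is trivial, and its image has finite index. So $\pi_1(U_b)$ is finite.

Put $\Sigma^\circ=\Sigma\setminus Z'$. The subgroup $\sigma_*\pi_1(\Sigma^\circ)$ of $\pi_1(\cU(\CC)|_{\Sigma^\circ})$ has finite index. It defines a finite \'etale cover, algebraic by the Riemann existence theorem. The section $\sigma$ lifts to this cover, and the fibers of the cover over $\Sigma^\circ$ are connected and simply connected.

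Affine lines lift to \'etale covers. Hence the generic fiber of the cover has a rationally connected smooth compactification, and so has a $\CC(B)$-point by \cite{GHS,KMM}. Over a small circle around a point $s'$ above $v'$, this point is homotopic to the lift of $\sigma$, because the fibers are simply connected. We may therefore change $\sigma$ near $s'$ so that it equals the image of this point in $U$, and make the conjugate change at the conjugate point.

Near $v'$ the section $\sigma$ is now an $F^h_{v'}$-point of $U$. Extend the model over $v'$ so that this point becomes integral. Then $\sigma$ extends across $v'$.

\bigskip
{\sc Step 3. Approximation.}

Apply Theorem \ref{thm:runge} with the single place $v$. Take for $\Omega$ a union of small closed discs around the points above the $b_i$, and for $\Lambda$ the divisor given by the required orders. This proves (1).

For the last assertion, consider an adelic point away from $S$ and a basic neighborhood of it. After shrinking, the neighborhood is defined by a model in which all components of the adelic point are integral, together with congruences at finitely many places. This model is surjective and has a local real section near each real point of $B$.

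Suppose that all but finitely many real fibers are connected. Then the local sections at the exceptional places can be joined over the intermediate arcs, as in Step 5 of Section \ref{sec:runge}. So (2) holds, and the neighborhood contains a rational point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
Let $B$ be the smooth completion of $C$, and let $f\in\RR[C]$ be a nonzero sum of $k$-th powers. Consider
\[
U:\quad x_0^k+\cdots+x_k^k=f .
\]
Its closure $X\subset\PP^{k+1}$ is smooth, the boundary $D\subset\PP^k$ is the Fermat hypersurface of degree $k$, and
\[
T_X(-\log D)=\ker\big((x_i^{k-1}):\cO_X(1)^{k+1}\longrightarrow\cO_X(k)\big).
\]
The general fibers of $U$ are Milnor fibers of an isolated singularity and have dimension $k\geq2$. So $U$ is simply connected.

We check that every complex place $v$ is isotropic. After rescaling the $x_i$, we may assume that $f\in t\CC[[t]]\subset F_v$. The Fano variety $D_\CC$ has a very free rational curve, given by a vector $a(w)$ of polynomials of degree at most $e$ without common zero on $\PP^1$. The bundle
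\[
E=\ker\big((a_i^{k-1}):\cO(e)^{k+1}\to\cO(ke)\big)
\]
is the Euler extension of $a^*T_D$ by $\cO$. This extension is not split, since its class pulls back along $da$ to $c_1(\cO(e))\neq0$. So $E$ is ample.

In particular $H^1(E)=0$, which says that $a\mapsto\sum a_i^k$ is submersive at $a$. By Hensel's lemma, $a$ lifts to a solution of $\sum a_i(w)^k=f$ of degree $e$ over $\CC[[t]]$. The pull-back of $T_X(-\log D)$ along this $\A^1$-curve specializes to $E$, so it is ample.

Now let $v$ be a complex place outside $C$. Almost all real fibers of $U$ are spheres of dimension $k$. By Theorem \ref{thm:strong}, $U$ satisfies strong approximation off $v$. It remains to find an $F_b$-point at each place $b\neq v$, with integral coordinates when $b\in C$.

If $b$ is real, then $f$ has order divisible by $k$ and positive leading coefficient at $b$, and we take $(f^{1/k},0,\dots,0)$. The same point works at a complex place of $C$ where $f$ is a unit. At a complex zero of $f$, take $((f-1)^{1/k},1,0,\dots,0)$. The complex places outside $C$ are isotropic, so they have local points. Strong approximation now gives a solution with all $x_i\in\RR[C]$.
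\end{proof}

\end{document}
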